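\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\epsilon}
\newcommand{\g}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\lam}{\lambda}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title{The rate of escape of random walks on linear and metabelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which finitely generated linear groups, over any field, carry a simple random walk with escape exponent $1/2$. In characteristic zero, every other infinite linear group has expected displacement at least of order $n^{3/4}$. On an infinite finitely generated metabelian group, the expected displacement is of order $n^{1/2}$, of order $n^{3/4}$, sublinear but at least of order $n/\log n$, or linear. An algebraic criterion decides the case, for all generating sets at once. The same estimates complete the classification of linear groups with the Liouville property, as conjectured by Erschler and Frisch.
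\end{abstract}

\keywords{entropy, linear group, Liouville property, Mahler measure, metabelian group, polycyclic group, random walk, rate of escape.}
\subjclass[2020]{60B15, 20F65, 20F16.}

\maketitle

\section{Introduction}

How far does a random walk $X_n$ on a finitely generated group $G$ travel in $n$ steps? Fix a word length $|\cdot|$, and call the walk \emph{adapted} if its step law is symmetric and has a finite generating set as its support. For such a walk, $\E|X_n|$ grows linearly if $G$ is non-amenable, and at least like $n^{1/2}$ if $G$ is infinite \cite{LP}. Between these extremes we use the terminology of Revelle \cite{Re} and Thompson \cite{Th}. We write $f\preceq g$ if $f(n)\le Cg(n)$ for large $n$, and $f\simeq g$ if $f\preceq g\preceq f$.

\begin{definition}[Rates of escape]
A random walk has \emph{displacement exponent $\al$} if $\E|X_n|\simeq n^\al$. It has \emph{$\al$-tight degree of escape} if, for some $c,C,\beta>0$ and all $n\ge1$, $x\ge0$,
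\[
P(|X_n|>cn^\al)\ge c,\qquad P(|X_n|>xn^\al)\le C\exp(-cx^\beta).
\]
It has \emph{escape exponent $1/2$} if both properties hold with $\al=1/2$ and, almost surely,
\[
0<\limsup_{n\to\infty}\frac{|X_n|}{\sqrt{n\log\log n}}<\infty .
\]
\end{definition}

Thompson \cite{Th} obtained escape exponent $1/2$ for torsion-free polycyclic groups with an exponentially distorted nilpotent kernel, and for particular walks on some abelian-by-cyclic groups. The distortion hypothesis has since been removed. The bound $\E|X_n|\preceq n^{1/2}$ holds on all polycyclic groups \cite{PZ} and on solvable groups of finite Pr\"ufer rank \cite{CT,EZ}. The strongest result in this line is due to Brieussel, Tessera and Zheng \cite{BTZ}: if $G$ is virtually solvable of finite Pr\"ufer rank, then every adapted walk satisfies
\begin{equation}\label{eq:BTZ}
P\Big(\max_{k\le n}|X_k|\ge x\sqrt n\Big)\le C\exp(-cx^2).
\end{equation}
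Faster rates are known on wreath products. The standard walks on $\Z\wr\Z$, $\Z_2\wr\Z^2$, $\Z\wr\Z^2$ and $\Z_2\wr\Z^3$ have expected displacement of order $n^{3/4}$, $n/\log n$, $n/\sqrt{\log n}$ and $n$ respectively \cite{Er,Re,KV}.

Polycyclic groups are linear. We will find all linear groups for which Thompson's conclusion holds, and we will find the exponent of every metabelian group. The answers involve the following invariants, which are modelled on the Krull dimension used by Jacoboni \cite{Ja} and on the blocks of Erschler and Frisch \cite{EF}.

\begin{definition}[Weights]
Let $G_0$ have finite index in $G$, let $U$ be normal in $G_0$, and let $K$ be a field. A \emph{weight} of $G$ is a pair of homomorphisms $\chi:G_0\to K^\times$ and $\iota:U\to(K,+)$, with $\iota\neq0$, such that
\[
\iota(gug^{-1})=\chi(g)\iota(u)\qquad(g\in G_0,\ u\in U).
\]
Let $k_\chi$ be the subfield generated by $\chi(G_0)$. Let $\dim\chi$ be its transcendence degree over the prime field, plus one if the characteristic is zero. Put
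\[
\de(\chi)=\min\{\dim\chi,\ \operatorname{rank}\chi(G_0)\}.
\]
The weight is \emph{thick} if $\chi(G_0)$ is infinite and $\iota(U)$ spans an infinite-dimensional space over $k_\chi$. We write $\dim(G)$ and $\de(G)$ for the suprema of $\dim\chi$ and $\de(\chi)$ over all weights.
\end{definition}

Thus $\dim\chi$ is the Krull dimension of the ring generated by $\chi(G_0)$, and $\de(\chi)=\dim\chi$ in positive characteristic. Section \ref{sec:summary} explains how to compute these numbers for a metabelian group.

\begin{theorem}\label{thm:linear}
Let $G$ be an infinite finitely generated linear group over a field. The following are equivalent.
\begin{enumerate}[(a)]
\item Some adapted random walk on $G$ has $\liminf \E|X_n|/\sqrt n<\infty$.
\item Every adapted random walk on $G$ has escape exponent $1/2$.
\item $G$ is virtually solvable, $\dim(G)\le1$, and no weight of $G$ is thick.
\end{enumerate}
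In characteristic zero these conditions hold exactly when $G$ is virtually solvable of finite Pr\"ufer rank, and otherwise $\E|X_n|\succeq n^{3/4}$ for every adapted walk.
\end{theorem}

In characteristic zero, the implication (c)$\Rightarrow$(b) rests on \eqref{eq:BTZ}; what we add is that the class in \cite{BTZ} is the largest possible, and that there is a gap above it. In positive characteristic we obtain further diffusive groups, among them every amenable linear group over a global function field (Corollary \ref{cor:global}).

\begin{theorem}\label{thm:meta}
Let $X_n$ be any adapted random walk on an infinite, finitely generated, virtually metabelian group $G$.
\begin{enumerate}
\item If $\dim(G)\le1$, the walk has escape exponent $1/2$.
\item If $\dim(G)\ge2$ and $\de(G)\le1$, the walk has displacement exponent $3/4$ and $3/4$-tight degree of escape.
\item If $\de(G)=2$, then $\E|X_n|\succeq n/\log n$ and $\E|X_n|=o(n)$.
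\item If $\de(G)\ge3$, then $\E|X_n|\simeq n$.
\end{enumerate}
\end{theorem}

The line between the last two cases is the Liouville property. Erschler and Frisch \cite{EF} decided this property for linear groups of positive characteristic. In characteristic zero they gave a sufficient condition and conjectured that it is necessary \cite[Question 1]{EF}. In our notation, the case they left open is that of a weight in characteristic zero with $\dim\chi=\de(\chi)=3$. They treated some examples, and with Rychnovsky \cite{EFR} they treated the torsion-free Baumslag group and other groups defined by a polynomial with a spacing property. We settle the general case.

\begin{theorem}\label{thm:liouville}
Let $G$ be finitely generated, and either virtually metabelian or linear and virtually solvable. If $\de(G)\ge3$, then every non-degenerate random walk of finite entropy on $G$ has non-trivial Poisson boundary. If $\de(G)\le2$, then every adapted walk has trivial Poisson boundary.
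\end{theorem}

Here \emph{non-degenerate} means that the support generates $G$ as a semigroup. The second assertion is essentially in \cite{EF}, and we include a proof.

\begin{cor}
On a finitely generated linear group, neither diffusivity nor positivity of the speed depends on the adapted walk. On an infinite finitely generated metabelian group, $\log\E|X_n|/\log n$ tends to $1/2$, $3/4$ or $1$, and the limit does not depend on the adapted walk.
\end{cor}

\textit{Remark.} Two questions are left open. We do not find the exact order of $\E|X_n|$ in case (3) of Theorem \ref{thm:meta}. The wreath products above show that it varies with the group and that our lower bound is attained. We also do not prove a gap up to $n^{3/4}$ for linear groups of positive characteristic.

We begin with some comparison lemmas. Section \ref{sec:lower} contains the lower bounds, whose main ingredient is a system of coalescing walks. The three theorems are proved in Sections \ref{sec:linear}--\ref{sec:liouville}, and we end with examples.

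\section{Comparison lemmas for the displacement of a random walk}

Throughout, $C$ and $c$ are positive constants that may change from line to line, and $[g,h]=ghg^{-1}h^{-1}$. We write $H$ for Shannon entropy. Since balls grow at most exponentially, $H(X)\le C(1+\E|X|)$ for every random element $X$ of $G$.

\begin{lemma}\label{lem:index}
Let $X_n$ be adapted and let $G_0<G$ have finite index. Let $\mu_0$ be the average of the point mass at the identity and the law of $X_n$ at its first return to $G_0$. Then $\mu_0$ is symmetric and non-degenerate on $G_0$, and has an exponential moment. The $\mu_0$-walk can be realized as $W_m=X_{\tau_m}$, where for some $\kappa>0$ and $m=\lfloor n/\kappa\rfloor$ we have
\[
\E|\tau_m-n|=O(\sqrt n),\qquad \E|W_m^{-1}X_n|=O(\sqrt n).
\]
\end{lemma}
\begin{proof}
The cosets $G_0X_n$ form a finite irreducible chain. Hence $\tau_m$ is a sum of $m$ independent, identically distributed variables with exponential tails, and we let $\kappa$ be their mean. Symmetry follows by reversing excursions.
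\end{proof}

Lower bounds of larger order than $\sqrt n$ may therefore be proved for $\mu_0$. The construction also applies to any non-degenerate measure of finite entropy. In that case $\mu_0$ is again non-degenerate of finite entropy, and it has the same Poisson boundary \cite{Fu,HLT}.

\begin{lemma}\label{lem:tails}
Let $X_n$ be adapted, let $1/2\le\al<1$, and suppose that $P(|X_n|>C_0n^\al)\le1/4$ for all $n$. Then $X_n^*=\max_{k\le n}|X_k|$ satisfies
\[
P(X^*_n>xn^\al)\le C\exp(-cx^{1/(1-\al)}).
\]
If $\al=1/2$ and $G$ is infinite and virtually solvable, the walk has escape exponent $1/2$.
\end{lemma}
\begin{proof}
Use the word length given by the support. Stopping when $|X_k|$ first exceeds $2C_0n^\al$ gives $\frac34P(X_n^*>2C_0n^\al)\le\frac14$. The strong Markov property then gives $P(X_n^*>j(2C_0n^\al+1))\le3^{-j}$, so $\E\exp(cX_n^*/n^\al)\le e$ for some $c>0$. Cut $[0,n]$ into $m\le n$ nearly equal intervals and apply the exponential Markov inequality. This yields $P(X_n^*>Cm^{1-\al}n^\al)\le e^{-m}$, which is trivial for $m>n$. The tail bound follows.

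Let $\al=1/2$. The tail bound, \cite{LP} and the Paley--Zygmund inequality give the displacement exponent and the tight degree of escape. The Borel--Cantelli lemma along $n=2^j$ gives the upper half of the law of the iterated logarithm. For the lower half, some $G_0$ of finite index maps onto $\Z$, and we apply the classical law to the image of $W_m$.
\end{proof}

The next lemma is a form of Carne's inequality \cite{Ca}. It bounds word length by means of counting alone.

\begin{lemma}\label{lem:carne}
Let $X_n$ be adapted, with word length given by its support. Let $\cZ,\Omega\subset G$ be finite and non-empty, and suppose $|z|\le\ell$ for $z\in\cZ$. Then for $D>0$,
\[
P(X_n\in\Omega,\ |X_n|\ge2\ell+D)\le2e^{-D^2/2n}\big(|\cZ\Omega|/|\cZ|\big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $\Omega'=\{g\in\Omega:|g|\ge2\ell+D\}$, so that $\cZ$ and $\cZ\Omega'$ are at distance at least $D$. The Markov operator satisfies $\mathsf P^n=\E\,T_{|S_n|}(\mathsf P)$, where $S_n$ is simple random walk on $\Z$ and $T_k$ is the Chebyshev polynomial of degree $k$. Since $\|T_k(\mathsf P)\|\le1$,
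\[
|\cZ|\,P(X_n\in\Omega')\le\langle1_\cZ,\mathsf P^n1_{\cZ\Omega'}\rangle\le P(|S_n|\ge D)\sqrt{|\cZ|\,|\cZ\Omega|}.\qedhere
\]
\end{proof}

Finally, we need a standard collection argument of the kind used in \cite{Th}.

\begin{lemma}\label{lem:collect}
Let $N\le G_0$ be normal subgroups of $G$, with $G_0$ of finite index and $G_0/N\cong\Z^k$. There is a finite set $E\subset N$ with the following property. Suppose a word represents an element of $N$, and its prefixes project into the ball of radius $R\ge1$ in $G/N$. Then this element is a product of conjugates $gag^{-1}$ with $a\in E$, $g\in G_0$ and $|g|\le CR$.
\end{lemma}
\begin{proof}
Generate $G_0$ by lifts $t_1,\dots,t_k$ of a basis of $\Z^k$ and finitely many elements of $N$. Rewriting the word in these generators moves its prefixes a bounded distance. Put $\sigma(q)=t_1^{q_1}\cdots t_k^{q_k}$. The word is a product of terms $\sigma(q)s\,\sigma(q+\bar s)^{-1}$, where $s$ is a generator and $|q|\le CR$. For $s\in N$ such a term has the required form. For $s=t_i^{\pm1}$, move $s$ to its place one letter at a time. Each exchange contributes a conjugate of some $[t_i^{\pm1},t_j^{\pm1}]^{\pm1}$ by a word of length at most $CR$.
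\end{proof}

\section{Weights and lower bounds for the rate of escape}\label{sec:lower}

In this section $(\chi,\iota)$ is a weight defined on $G_0$ and $U$. Note that $\chi(U)=1$. The walk $W_n$ on $G_0$ has a non-degenerate step law $\mu$ that charges the identity. Our first goal is the following estimate.

\begin{prop}\label{prop:entropy}
If $\de(\chi)\ge2$, then $H(W_n)\succeq n/\log n$. If $\de(\chi)\ge3$, then $H(W_n)\succeq n$.
\end{prop}

As in \cite{EF}, we isolate part of the randomness of the walk. Given a finitely supported probability measure $\nu$ on $G_0$, we can write $\mu^{*l}=\theta\nu+(1-\theta)\nu'$ for some $l\ge1$, some $0<\theta<1$ and some probability measure $\nu'$. Run the walk in blocks of $l$ steps, and call a block \emph{marked} when it is drawn from $\nu$. Suppose the $j$th marked block is $u_jg_j$, where $u_j\in U$ is independent of $g_j$. Let $Y_j$ be the value of $\chi$ at the start of this block. Let $W'$ be the product obtained from $W_{ln}$ by deleting all the $u_j$. Neither $W'$ nor the $Y_j$ depend on the $u_j$. Moving the $u_j$ to the left gives
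\begin{equation}\label{eq:insert}
W_{ln}=uW',\qquad u\in U,\qquad \iota(u)=\sum_jY_j\,\iota(u_j).
\end{equation}

\subsection{Sums with random coefficients}

For a finite set $A\subset K^\times$ let
\[
F(A)=H\Big(\sum_{\g\in A}\e_\g\g\Big),
\]
where the $\e_\g$ are independent and uniform on $\{0,1\}$. The function $F$ is increasing, $F(\g A)=F(A)$, and $F(A)\le|A|\log2$. Put $F(\g\mid A)=F(A\cup\{\g\})-F(A)$. This decreases as $A$ grows, by the inequality
\[
H(X+Y+Z)-H(X+Y)\le H(X+Z)-H(X)
\]
for independent variables \cite{KV}.

For $\g_1,\dots,\g_d\in K^\times$ write $\g^z=\prod\g_i^{z_i}$ and $B_r=\{\g^z:z\in\{0,\dots,r-1\}^d\}$. The next lemma is a several-variable analogue of the lower bound of Breuillard and Varj\'u \cite{BV} for Bernoulli convolutions.

\begin{lemma}\label{lem:box}
If $\de(\chi)\ge d$, there are multiplicatively independent $\g_1,\dots,\g_d\in\chi(G_0)$ and $h>0$ such that $F(B_r)\ge hr^d$ for all $r$.
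\end{lemma}
\begin{proof}
If $k_\chi$ has transcendence degree at least $d$, choose the $\g_i$ algebraically independent and take $h=\log2$. Otherwise the characteristic is zero and the transcendence degree is $d-1$. Choose multiplicatively independent $\g_1,\dots,\g_d$ of which the first $d-1$ are algebraically independent. The kernel of evaluation $\Z[x_1,\dots,x_d]\to K$ is then generated by an irreducible polynomial $f$.

Let $\mathsf M(f)=\exp\int\log|f|$ be its Mahler measure, the integral being over the unit torus. A non-zero integer polynomial has $\mathsf M>1$ unless it is, up to sign, a monomial times a product of cyclotomic polynomials evaluated at non-constant Laurent monomials \cite{Bo}. The $\g_i$ are multiplicatively independent, so $\mathsf M(f)>1$.

Give polynomials the $\ell^2$ norm of their coefficients. Let $\Lambda$ be the lattice with basis $x^zf$, $z\in\{0,\dots,r-1\}^d$, ordered lexicographically. If $g$ is a real polynomial with leading coefficient $1$, Jensen's formula and inequality give
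\[
\|fg\|\ge\mathsf M(f)\mathsf M(g)\ge\mathsf M(f).
\]
So every Gram--Schmidt vector of this basis has length at least $\mathsf M(f)$. Summing over one coordinate at a time, we get for every real polynomial $w$ and $\sigma>0$
\begin{equation}\label{eq:theta}
\sum_{u\in\Lambda}e^{-\|u+w\|^2/2\sigma^2}\le\big(1+\sqrt{2\pi}\,\sigma/\mathsf M(f)\big)^{r^d}.
\end{equation}

Let $\xi=\sum_z\xi_zx^z$, where $z\in\{0,\dots,r-1\}^d$ and the $\xi_z$ are independent sums of $q$ fair bits. Their variance is $\sigma^2=q/4$. Given $\xi(\g)$, the polynomial $\xi$ lies in one coset of $\Lambda$. Apply Gibbs' inequality $H\le\E\Phi+\log\sum e^{-\Phi}$ on this coset, with $\Phi=\|\xi-\E\xi\|^2/2\sigma^2$. By \eqref{eq:theta},
\[
H(\xi\mid\xi(\g))\le r^d\Big(\tfrac12+\log\big(1+\sqrt{2\pi}\,\sigma/\mathsf M(f)\big)\Big).
\]
On the other hand $H(\xi)=r^d(\frac12\log(2\pi e\sigma^2)+o(1))$ as $q\to\infty$. Hence, uniformly in $r$,
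\[
H(\xi(\g))\ge r^d(\log\mathsf M(f)-o(1)).
\]
Since $H(\xi(\g))\le qF(B_r)$, it remains to fix a large $q$.
\end{proof}

A random walk on $\chi(G_0)$ may spend almost no time in the subgroup generated by the $\g_i$. The next lemma nevertheless transfers the estimate from boxes to its trajectory.

\begin{lemma}[Coalescence lemma]\label{lem:coalesce}
Let $\g_i$ and $h$ be as above. Let $Y_0=1$ and $Y_t=Y_{t-1}\g^{\eta_t}\beta_t$, where the $\eta_t$ are uniform on $\{0,1\}^d$, the $\beta_t$ are random elements of $\chi(G_0)$, and all of these are independent. Then for all $L,J\ge1$,
\[
\E F(1\mid\{Y_L,Y_{2L},\dots,Y_{JL}\})\ge h-C\sum_{j=1}^J(jL)^{-d/2},
\]
where $C$ depends only on $d$.
\end{lemma}
\begin{proof}
Attach an independent fair bit to each pair (time, site of $\Z$). Start a particle at each site. At every step, a particle moves right by the bit attached to the current time and site. Particles keep their order and coalesce when they meet. The gap between two neighbours is a lazy simple random walk absorbed at zero, so it is non-zero at time $t$ with probability at most $C/\sqrt t$. Hence $r$ consecutive particles occupy on average at most $1+Cr/\sqrt t$ sites at time $t$.

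Take $d$ independent systems of this kind. Let $Z_t(z)\in\Z^d$ list the positions of the particles started at $z_1,\dots,z_d$. With the same $\beta_t$ for all $z$, put
\[
S_z=\{\beta_1\cdots\beta_{jL}\,\g^{Z_{jL}(z)}:1\le j\le J\},\qquad S=\bigcup_{z\in\{0,\dots,r-1\}^d}S_z .
\]
Then $S_z$ has the law of $\g^z\{Y_L,\dots,Y_{JL}\}$, and $\E|S|\le\sum_j(1+Cr/\sqrt{jL})^d$. The properties of $F$ give
\[
hr^d\le F(B_r\cup S)\le F(S)+\sum_zF(\g^z\mid S)\le|S|\log2+\sum_zF(\g^z\mid S_z).
\]
Take expectations, divide by $r^d$, and let $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:entropy}]
Let $d$ be $2$ or $3$ according to the case, and choose $\g_i=\chi(s_i)$ by Lemma \ref{lem:box}. Rescale $\iota$ so that $\iota(a)=1$ for some $a\in U$. Let $\nu$ be the law of $a^\e s_1^{\eta_1}\cdots s_d^{\eta_d}$, where the exponents are independent fair bits. Condition on everything except the bits $\e$. By \eqref{eq:insert},
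\[
H(W_{ln})\ge\E F(\{Y_1,\dots,Y_{m_n}\}),
\]
where $m_n$ is the number of marked blocks among the first $n$. The increments of $(Y_j)$ are identically distributed and have the form in Lemma \ref{lem:coalesce}, with $\beta$ the contribution of a run of unmarked blocks.

Take $L$ a large constant if $d=3$, and a large multiple of $\log n$ if $d=2$. Put $J=\lfloor\theta n/2L\rfloor$. Then $C\sum_{j\le J}(jL)^{-d/2}\le h/2$. Add the points $Y_{1+JL},\dots,Y_{1+L},Y_1$ one at a time, in this order. By Lemma \ref{lem:coalesce}, each of the $J+1$ additions raises $\E F$ by at least $h/2$. Since $P(m_n\le JL)\to0$, we conclude that $H(W_{ln})\ge(h/2-o(1))(J+1)$. Finally, $H(W_n)$ is non-decreasing in $n$.
\end{proof}

\subsection{Local times}

Let $v:G_0\to\Z$ be a non-zero homomorphism that vanishes on $U$, and suppose $\nu$ is supported in $U$. Let $\ell(y)$ count the marked blocks, among the first $n$, that start at a point where $v=y$. The classical concentration bound $\sup_yP(v(W_t)=y)\le C/\sqrt{1+t}$ gives
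\[
\E\sum_y\ell(y)^2\le\theta n+2\theta^2n\sum_{i=0}^n\frac{C}{\sqrt{1+il}}.
\]
So for large $n$, with probability at least $1/2$,
\begin{equation}\label{eq:local}
\sum_y\ell(y)\ge\frac{\theta n}2,\qquad\sum_y\ell(y)^2\le\frac{C\theta^2n^2}{\sqrt{ln}}.
\end{equation}
Here $C$ depends on $\mu$ and $v$, but not on $\nu$, $l$ or $\theta$.

\begin{prop}\label{prop:thick}
If the weight is thick and $K$ has positive characteristic, then $H(W_n)/\sqrt n\to\infty$.
\end{prop}
\begin{proof}
The group $\chi(G_0)$ is infinite and finitely generated, so it contains a transcendental element. Some discrete valuation of $k_\chi$ is therefore non-zero on it. Let $v$ be the composite of $\chi$ with this valuation. Given $D$, choose $a_1,\dots,a_D\in U$ whose images under $\iota$ are linearly independent over $k_\chi$. Let $\nu$ be the law of $a_1^{\e_1}\cdots a_D^{\e_D}$. Elements with distinct valuations have distinct subset sums, so \eqref{eq:insert} gives
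\[
H(W_{ln})\ge D\log2\cdot\E\,\#\{y:\ell(y)>0\}.
\]
By \eqref{eq:local} and the Cauchy--Schwarz inequality, this is at least $cD\sqrt{ln}$ for large $n$, with $c$ independent of $D$.
\end{proof}

Recall that the Hirsch length of a solvable group is the sum of the torsion-free ranks of the factors of its derived series. It is unchanged on passing to a subgroup of finite index.

\begin{prop}\label{prop:34lower}
Let $G$ be finitely generated, virtually nilpotent-by-abelian, and of infinite Hirsch length. Then $\dim(G)\ge2$, and $\E|X_n|\succeq n^{3/4}$ for every adapted walk.
\end{prop}
\begin{proof}
Let $N$ be nilpotent and normal in a subgroup $G_0$ of finite index, with $Q=G_0/N$ abelian. The $\Z Q$-module $M=N/[N,N]$ is finitely generated. The lower central factors of $N$ are quotients of tensor powers of $M$, so $M\otimes\Q$ has infinite dimension. Its support thus contains a prime $\fp$ of $\Q Q$ with $\Q Q/\fp$ of infinite dimension. If $K$ is the fraction field of $\Q Q/\fp$, then $M\otimes_{\Z Q}K\ne0$. This gives a weight with $U=N$ and $\dim\chi\ge2$. If $\chi(G_0)$ has rank at least $2$, Proposition \ref{prop:entropy} and Lemma \ref{lem:index} finish the proof.

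Otherwise, shrink $G_0$ so that $\chi(G_0)=\langle x\rangle$, where $x=\chi(t)$ is transcendental. Write $\chi=x^v$. The map $b(g)=\iota([t,g])$ satisfies $b(gg')=b(g)+\chi(g)b(g')$, and $b=(x-1)\iota$ on $N$. Fix $a\in N$ with $b(a)\ne0$. Compose $b$ with a $\Q(x)$-linear map $K\to\Q(x)$ that does not kill $b(a)$, and clear the denominators of its values on generators. Now $b$ takes values in $\Z[x^{\pm1}]$, and the $\ell^1$ norm of its coefficients satisfies $\|b(g)\|_1\le C|g|$.

Take the walk $W_n$ of Lemma \ref{lem:index}, with marked blocks $a^{\e_j}$. Then $b(W_{ln})=b(W')+b(a)\sum_j\e_jY_j$. Let $x^{y_0}$ occur in $b(a)$. Condition on everything except the $\e_j$ with $Y_j=x^y$. The coefficient of $x^{y+y_0}$ is then a constant plus a non-zero integer multiple of a sum of $\ell(y)$ fair bits. Its absolute value has mean at least $c\sqrt{\ell(y)}$. By H\"older's inequality and \eqref{eq:local},
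\[
\E|W_{ln}|\ge c\,\E\sum_y\sqrt{\ell(y)}\ge c\,\E\frac{(\sum\ell(y))^{3/2}}{(\sum\ell(y)^2)^{1/2}}\succeq n^{3/4}.\qedhere
\]
\end{proof}

\section{Linear groups}\label{sec:linear}

We now prove Theorem \ref{thm:linear}. Most of the work lies in the upper bound in positive characteristic. We first show that in dimension one a polynomial can be pushed onto the coordinate axes. Put $R_i=\Z[x_1^{\pm1},\dots,x_i^{\pm1}]$, and measure exponents $j\in\Z^i$ in the $\ell^1$ norm.

\begin{lemma}\label{lem:axes}
Let $J$ be an ideal of $R_i$ that contains a positive integer, with $\dim R_i/J\le1$. There are a finite set $\mathcal F\subset J$ and a constant $C$ such that every $u\in R_i$ with exponents of norm at most $r$ can be written
\[
u=\sum_{l=1}^i\sum_{|w|\le C}x^wu_{l,w}(x_l)+\sum_{f\in\mathcal F}g_ff .
\]
Here $u_{l,w}$ and $g_f$ have exponents of norm at most $r$, and the coefficients of $u_{l,w}$ are bounded by $C$.
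\end{lemma}
\begin{proof}
Order monomials first by $|j|$ and then lexicographically by $(|j_1|,\dots,|j_i|)$. Take $y=x_l^{\pm1}$ and $y'=x_{l'}^{\pm1}$ with $l\ne l'$. Each minimal prime over $J$ has a residue field of positive characteristic and transcendence degree at most one. It therefore contains an element of $\Z[y,y']$ with leading coefficient $1$. A power of the product of these elements lies in $J$, and we put it in $\mathcal F$. We also put in $\mathcal F$ a positive integer from $J$. Any monomial with two large exponents can now be replaced by a combination of smaller monomials. This process terminates, and we then reduce the coefficients modulo the integer.
\end{proof}

\begin{prop}\label{prop:charp}
Let $G$ be an infinite finitely generated linear group in characteristic $p>0$ that satisfies condition (c) of Theorem \ref{thm:linear}. Then every adapted walk on $G$ has escape exponent $1/2$.
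\end{prop}
\begin{proof}
Take the field $K$ to be algebraically closed. By the Lie--Kolchin--Mal'cev theorem, we may assume that a normal subgroup $G_0$ of finite index consists of upper triangular $s\times s$ matrices. Its unipotent elements form a nilpotent group $N$ of finite exponent, normal in $G$. After shrinking $G_0$, the group $Q=G_0/N$ is free abelian. Let $F_m\le N$ consist of the matrices whose first $m-1$ superdiagonals vanish. An entry on the $m$th superdiagonal is a homomorphism $\iota:F_m\to K$. If it is non-zero it defines a weight, with $\chi$ a ratio of two diagonal entries. We use (c) only through two consequences.
\begin{enumerate}[(A)]
\item The $\Z Q$-module $M=N/[N,N]$ has Krull dimension at most one. (Each prime in its support defines a weight.)
\item If $\iota$ is such an entry and $z=\chi(g)$ is transcendental for some $g\in G_0$, then $\iota(F_m)$ spans a finite-dimensional space over $\F_p(z)$.
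\end{enumerate}

\emph{Step 1: reduction to one direction.} By (A), each minimal prime $\fp$ of the support of $M$ has a finite or global residue field. In these global fields only finitely many valuations are non-zero on $Q$. Choose $t\in G_0$ on which none of these vanishes. Every $\Z Q/\fp$ is then integral over $\Z[t^{\pm1}]$, so $M$ is a finitely generated $\Z[t^{\pm1}]$-module. Replace $t$ by $t^{p^e}$, with $e$ large, to make it diagonalizable. As $N$ is nilpotent, it is generated by the elements $a_j=t^jat^{-j}$, where $j\in\Z$ and $a$ lies in a finite set $A$. Put
\[
N_r=\langle a_j:a\in A,\ |j|\le r\rangle .
\]
If $g$ is a generator of $G_0$, then $gtg^{-1}=ut$ with $u\in N$, and $(ut)^j\in N_{|j|+C}\,t^j$. Hence $gN_rg^{-1}\subset N_{r+C}$.

Let $R$ be one plus the maximal displacement of the walk in $G/N$ up to time $n$. Lemma \ref{lem:collect} shows that $X_n=uw$ with $u\in N_{CR}$ and $|w|\le R$. By \eqref{eq:BTZ} for $G/N$ and Lemma \ref{lem:tails}, it suffices to prove that
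\begin{equation}\label{eq:Nr}
|u|\le Cr\qquad\text{for all }u\in N_r,\ r\ge1.
\end{equation}

\emph{Step 2: relations among commutators.} Write $\Gamma_i$ for the terms of the lower central series. For $\mathbf a=(a^1,\dots,a^i)\in A^i$ and $j\in\Z^i$, let $\phi_{\mathbf a}(j)=[a^1_{j_1},\dots,a^i_{j_i}]$ be the left-normed commutator. For a map $\psi:\Z^i\to N$ and $f=\sum f_wx^w\in R_i$, put
\[
(f\psi)(j)=\prod_w\psi(j+w)^{f_w},
\]
with the factors in a fixed order. Let $J_i$ be the set of $f$ for which there is a constant $C$ with
\[
(f\phi_{\mathbf a})(j)\in\Gamma_{i+1}(N_{|j|+C})\qquad\text{for all }\mathbf a\text{ and }j .
\]
Commutators of length $i$ commute and are multilinear modulo $\Gamma_{i+1}$. So $J_i$ is an ideal, it contains $J_{i-1}$, and it contains the exponent of $N$.

We claim that $\dim R_i/J_i\le1$. This is clear for $i=1$. Suppose it holds for $i-1$, and that a prime $\fp\supset J_i$ has $\dim R_i/\fp\ge2$. Modulo $\fp$, the variable $x_i$ is then transcendental over $R_{i-1}$. In particular $x_1\cdots x_i$ is transcendental over $\F_p$ modulo $\fp$.

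Fix $\mathbf a$ and put $\psi_1=\phi_{\mathbf a}$. We construct $f_m\notin\fp$ so that $\psi_{m+1}=f_m\psi_m$ takes values in $F_{m+1}$. The entries of any such $\psi_m(j)$ are polynomials in the entries of finitely many matrices $a_{j_l+w}$. They are therefore finite linear combinations of exponentials $\lam^j$ with $\lam\in(K^\times)^i$. Consider an entry on the $m$th superdiagonal,
\[
\iota(\psi_m(j))=\sum_\lam c_\lam\lam^j,\qquad c_\lam\ne0 .
\]
Since $\psi_m(j+(1,\dots,1))=t\psi_m(j)t^{-1}$, each $\lam$ that occurs satisfies $\lam_1\cdots\lam_i=z$, where $z=\chi(t)$. Let $\fq_\lam$ be the kernel of evaluation $R_i\to K$ at $\lam$. We show that $\fq_\lam\not\subset\fp$.

If $z$ is algebraic, then $\fq_\lam$ contains $(x_1\cdots x_i)^e-1$ for some $e\ge1$, and $\fp$ does not. If $z$ is transcendental, then by (B) the entry is a finite $K$-linear combination of $\F_p(z)$-valued functions of $j$. Its images under all automorphisms of $K$ over $\F_p(z)$ thus lie in one finite-dimensional space of functions. Distinct exponentials are linearly independent, so each $\lam$ has only finitely many images under these automorphisms. Its coordinates are therefore algebraic over $\F_p(z)$. Hence $\dim R_i/\fq_\lam\le1$, and again $\fq_\lam\not\subset\fp$.

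Choose $f_m\notin\fp$ in the product of the $\fq_\lam$, over all entries of this superdiagonal. Then $\iota((f_m\psi_m)(j))=\sum c_\lam f_m(\lam)\lam^j=0$, as required. At the end, $\psi_s$ is identically trivial. Modulo $\Gamma_{i+1}(N_{|j|+C})$, the element $\psi_s(j)$ equals $((f_1\cdots f_{s-1})\phi_{\mathbf a})(j)$. The product of the polynomials $f_1\cdots f_{s-1}$ over all $\mathbf a$ therefore lies in $J_i$ but not in $\fp$. This contradiction proves the claim.

\emph{Step 3: short words.} Modulo $\Gamma_{i+1}(N_r)$, an element of $\Gamma_i(N_r)$ is a product $\prod_{\mathbf a}(u_{\mathbf a}\phi_{\mathbf a})(0)$, where $u_{\mathbf a}\in R_i$ has exponents of norm at most $ir$. Apply Lemma \ref{lem:axes} to $J_i$. The terms $g_ff$ contribute elements of $\Gamma_{i+1}(N_{Cr})$. Modulo this group, a term $x^w\sum_yc_yx_l^y$ contributes the single commutator
\[
\Big[a^1_{w_1},\dots,\prod_y(a^l_{w_l+y})^{c_y},\dots,a^i_{w_i}\Big].
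\]
The $c_y$ are bounded and $|y|\le ir$, so this commutator has length $O(r)$ when the product is taken in increasing order of $y$. There are boundedly many terms. Thus every element of $\Gamma_i(N_r)$ is a word of length $O(r)$ times an element of $\Gamma_{i+1}(N_{Cr})$. Since $N$ is nilpotent, \eqref{eq:Nr} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Clearly (b) implies (a). If $G$ is not virtually solvable, it is non-amenable by the Tits alternative, and $\E|X_n|\simeq n$. So assume that $G$ is virtually solvable, and hence virtually triangular.

Suppose a weight is thick or has $\dim\chi\ge2$. If its field has characteristic zero, then $\iota(U)$ has infinite rank, and Proposition \ref{prop:34lower} applies. Otherwise Proposition \ref{prop:entropy} or Proposition \ref{prop:thick} applies, together with Lemma \ref{lem:index}. In each case $\E|X_n|/\sqrt n\to\infty$. So (a) implies (c).

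In positive characteristic, (c) implies (b) by Proposition \ref{prop:charp}. In characteristic zero there are two cases. If $G$ has infinite Hirsch length, Proposition \ref{prop:34lower} shows that (c) fails and that $\E|X_n|\succeq n^{3/4}$. If the Hirsch length is finite, the unipotent subgroup is torsion-free nilpotent of finite Hirsch length. Then $G$ has finite Pr\"ufer rank, and (b) follows from \eqref{eq:BTZ} and Lemma \ref{lem:tails}.
\end{proof}

\section{Metabelian groups}\label{sec:meta}

Let $G$ be finitely generated and virtually metabelian. Choose normal subgroups $M\le G_0$ of $G$ with $M$ abelian, $G_0$ of finite index, and $Q=G_0/M$ free abelian. We regard $M$ as a finitely generated $\Z Q$-module. Each prime $\fp$ in its support defines a weight with $\dim\chi=\dim\Z Q/\fp$. In particular, $M$ has Krull dimension at most $\dim(G)$.

\subsection{Dimension one}

\begin{prop}\label{prop:dim1}
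If $M$ has Krull dimension at most one, then every adapted walk on $G$ satisfies \eqref{eq:BTZ}.
\end{prop}
\begin{proof}
Let $T$ be the torsion subgroup of $M$. It is normal in $G$ and has finite exponent. The space $M\otimes\Q$ has finite dimension, so $G/T$ has finite Pr\"ufer rank. Let $R$ be one plus the maximal displacement of the walk in $G/T$ up to time $n$. By \eqref{eq:BTZ} for $G/T$, it suffices to show that $|X_n|\le CR$.

Write $X_n=uw$ with $u\in T$ and $|w|\le R$. Let $(\Z Q)_r$ be the span of the ball of radius $r$ in $Q$, and put $M_r=(\Z Q)_rE$ with $E$ as in Lemma \ref{lem:collect}. That lemma gives $u\in T\cap M_{CR}$. The graded module $\bigoplus_rM_r$ is finitely generated over the Noetherian ring $\bigoplus_r(\Z Q)_r$. Hence so is $\bigoplus_r(T\cap M_r)$. There is thus a finite set $E'\subset T$ with $T\cap M_r\subset(\Z Q)_rE'$ for all $r$.

Apply Lemma \ref{lem:axes} to the annihilator of $T$. It writes $u$ as a sum of boundedly many elements $\sum_{|y|\le CR}c_yt_l^y\cdot a$. Here $t_l$ is a basis element of $Q$, the $c_y$ are bounded, and $a$ lies in a fixed finite set. Each such element has length $O(R)$.
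\end{proof}

\subsection{The exponent $3/4$}

In the next proof we do not construct a short word for $X_n$. We construct instead a set of short elements that is large enough for Lemma \ref{lem:carne}.

\begin{prop}\label{prop:34upper}
If $\de(G)\le1$, then $P(|X_n|>Cn^{3/4})\le1/4$ for all $n$.
\end{prop}
\begin{proof}
\emph{Step 1: coordinates.} Let $\fp$ be a prime in the support of $M$ with $\dim\Z Q/\fp\ge2$. As $\de(G)\le1$, this ring has characteristic zero and the image of $Q$ in it has rank one. So its dimension is exactly two, $\fp$ is minimal, and there are finitely many such primes $\fp_1,\dots,\fp_k$. After replacing $Q$ by a multiple of itself, we may assume that $\fp_i$ is the kernel of a map
\[
\Z Q\to\Z[x^{\pm1}],\qquad q\mapsto x^{v_i(q)},
\]
where $v_i:Q\to\Z$ is onto. Choose $t_i\in G_0$ with $v_i(t_i)=1$. The localization $V_i=M_{\fp_i}$ is a finite-dimensional vector space over $\Q(t_i)$. The ideal $\fp_i$ is generated by the elements $\g-1$ with $\g\in\ker v_i$, and it acts nilpotently on $V_i$.

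Let $M_i$ be the kernel of $M\to V_i$. Primary decomposition gives a submodule $M'$ such that $M/M'$ has dimension at most one and $M'\cap M_1\cap\dots\cap M_k=0$. Intersecting its finitely many conjugates, we may take $M'$ normal in $G$. Define
\[
b:G_0\to\bigoplus_iV_i,\qquad b(g)=\big((t_i-1)^{-1}[t_i,g]\big)_i .
\]
Then $b(gg')=b(g)+g\,b(g')$, and on $M$ the map $b$ is localization. So $g\in G_0$ is determined by $gM'$ and $b(g)$.

Choose a basis of each $V_i$ adapted to the filtration $\fp_i^jV_i$. We may take its elements of the form
\[
e_a=(\g_{a,1}-1)\cdots(\g_{a,j(a)}-1)m_a,\qquad\g_{a,l}\in\ker v_i,\quad m_a\in M'\cap\bigcap_{i'\ne i}M_{i'},
\]
where $j(a)$ is the level of $e_a$ in the filtration. This is possible because the last submodule has localization $V_i$ at $\fp_i$. Let $a$ index the union of these bases, and write $t_a$ for the corresponding $t_i$.

Take symmetric finite generating sets of $G_0$ and of each $\ker v_i$. Let $f$ be a common denominator for the values of $b$ on the former and the matrices of the latter. Put $e'_a=f(t_a)^{-j(a)-1}e_a$. Since each $\g-1$ raises the level, the lattice $\bigoplus_a\Z[t_a^{\pm1}]e'_a$ is $Q$-invariant. It contains $b(G_0)$.

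Put $r=\lceil\sqrt n\rceil$, and give this lattice the Hilbert norm
\[
\Big\|\sum_{a,y}c_{a,y}t_a^ye'_a\Big\|^2=\sum_{a,y}r^{-2j(a)}c_{a,y}^2 .
\]
We call $y$ the \emph{degree} of a coordinate. On $V_i$, an element $q\in Q$ acts as a power of $t_i$ times a unipotent matrix. By the binomial theorem, the entry of this matrix from level $j$ to level $j'>j$ is a Laurent polynomial of bounded degree, with coefficients $O((1+|q|)^{j'-j})$. Hence there are constants $C,D$, independent of $r$, with
\begin{equation}\label{eq:norms}
\|q\|\le C(1+|q|/r)^D,\qquad\|b(g)\|\le C(1+|g|)^{D+1}.
\end{equation}
Likewise, $\|\g_{a,l}^h-1\|\le Ch/r$ on $V_i$ for $1\le h\le r$.

\emph{Step 2: a typical set.} Let $W_m=g_1\cdots g_m$ be as in Lemma \ref{lem:index}, with $m=\lfloor n/\kappa\rfloor$. We use the forward and backward martingales of Naor and Peres \cite{NP}. Put $\beta=\E\,b(g_1)$, in the completion of the real span of the lattice, and
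\[
S=\sum_{u=1}^mW_{u-1}(b(g_u)-\beta).
\]
Let $\tilde S$ be the same sum formed from the increments $g_m^{-1},\dots,g_1^{-1}$. It has the same law as $S$. Expanding $b(W_m)$ and $b(W_m)=-W_mb(W_m^{-1})$ gives
\[
2b(W_m)=S-W_m\tilde S+\beta-W_m\beta .
\]
Martingale increments are orthogonal, so \eqref{eq:norms} and the moment bounds for the centred walk in $Q$ give $\E\|S\|^2\le Cn$. Therefore $\|b(W_m)\|/r$ is bounded in probability.

For an integer $A$, let $\Omega_0$ consist of the $g\in G_0$ such that $|gM'|\le Ar$ in $G/M'$, $\|b(g)\|\le Ar$, and $b(g)$ is supported in degrees $|y|\le Ar$. The degrees in $b(W_m)$ are at most a constant times one plus the maximal displacement in $G/M$ up to time $\tau_m$. Now use Lemma \ref{lem:index}, and Proposition \ref{prop:dim1} for $G/M'$. They allow us to fix $A$ so that, for all $n$,
\[
P(X_n\in\Omega)\ge7/8,\qquad\text{where }\Omega=\Omega_0\cdot\{g:|g|\le Ar\}.
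\]

\emph{Step 3: a large set of short elements.} Let $2^J\le r<2^{J+1}$ and $L=\lceil\sqrt r\rceil$. For $h\in\{1,2,4,\dots,2^J\}$ put
\[
w_{a,h}=(\g_{a,1}^h-1)\cdots(\g_{a,j(a)}^h-1)m_a\in M' .
\]
The vector $b(w_{a,h})$ equals $h^{j(a)}e_a$ plus terms of higher level. It is supported in bounded degrees and has norm at most $C(h/r)^{j(a)}$. Let $\cZ\subset M'$ be the set of sums
\[
\sum_{a,h}\sum_{|y|\le Ar}c_{a,h,y}\,t_a^y\,w_{a,h},
\]
with integer coefficients $0\le c_{a,h,y}<2^{j(a)}$ for $h<2^J$, and $0\le c_{a,h,y}<L$ for $h=2^J$.

Applying $\g^h-1$ to an element of $M$ amounts to taking its commutator with a word of length $O(h)$. So each element of $\cZ$ has length at most $C(rL+r\log r)\le Cn^{3/4}$.

Distinct choices of coefficients give distinct elements. To see this, look at the lowest level $j$ where two choices differ. For $j\ge1$, the numbers $\sum_hc_{a,h,y}h^j$ are expansions in base $2^j$ and so determine their digits. For $j=0$ there is only one digit. Hence
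\[
|\cZ|=\prod_a\big(L\,2^{Jj(a)}\big)^{2Ar+1}\ge e^{-Cr}\prod_a\big(Lr^{j(a)}\big)^{2Ar+1}.
\]

For $z\in\cZ$ we have $\|b(z)\|\le CL\sqrt r\le Cr$, since the contributions of the scales $h<2^J$ form a geometric series. Let $g\in\Omega_0$. The vector $b(zg)=b(z)+b(g)$ has norm at most $Cr$ and is supported in degrees $|y|\le Ar+C$. For each $a$, it therefore has $n_0=2Ar+O(1)$ integer coordinates, whose absolute values sum to at most $Cn_0Lr^{j(a)}$. There are at most $(CLr^{j(a)})^{n_0}$ such integer vectors. Also, $zgM'=gM'$ takes at most $e^{Cr}$ values. Thus $|\cZ\Omega_0|\le e^{Cr}|\cZ|$, and so $|\cZ\Omega|\le e^{Cr}|\cZ|$.

Lemma \ref{lem:carne}, applied with distance $C_1n^{3/4}$, now gives
\[
P\big(X_n\in\Omega,\ |X_n|\ge(C+C_1)n^{3/4}\big)\le2\exp\big(Cr-C_1^2\sqrt n/2\big).
\]
This is at most $1/8$ when $C_1$ is large.
\end{proof}

\section{The Liouville property}\label{sec:liouville}

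It remains to show that the speed vanishes when $\de(G)\le2$. The argument, including the use of paths that stay unusually close to the origin, is that of Erschler and Frisch \cite{EF}.

\begin{lemma}\label{lem:trivial}
In the setting of Section \ref{sec:lower}, suppose that $\iota$ is injective, that $\de(\chi)\le2$, and that $\mu$ is symmetric with finite second moment. Then every bounded harmonic function on $G_0$ factors through $G_0/U$.
\end{lemma}
\begin{proof}
Fix a non-trivial $a\in U$, rescale $\iota$ so that $\iota(a)=1$, and use marked blocks $a^{\e_j}$. With $Y_0=1$, the sequence $(Y_j)$ is a symmetric random walk on $\chi(G_0)$ with finite second moment. Put $\Sigma_m=\sum_{j=1}^m\e_jY_j$. Let $\Delta_m$ be the total variation distance between the laws of $\Sigma_m$ and $1+\Sigma_m$, given $(Y_j)$. It is non-increasing in $m$. If $\E\Delta_m\to0$, then \eqref{eq:insert} shows that the laws of $W_{ln}$ and $aW_{ln}$ merge in total variation. Every bounded harmonic $f$ then satisfies $f(ga)=f(g)$.

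If $\chi(G_0)$ has rank at most $2$, then $Y_j=1$ infinitely often, and $\Delta_m\to0$.

Otherwise $\dim\chi\le2$. Then $k_\chi$ is a finite extension of a rational function field, in at most two variables over $\F_p$ or at most one over $\Q$. Represent the generators of $\chi(G_0)$ by matrices over this field and clear denominators. A sum of at most $m$ elements from the ball of radius $R\ge1$ is then described by boundedly many polynomials of degree $O(R)$. Their coefficients lie in $\F_p$, or are integers of size at most $mC^R$. So such sums take at most $\exp(CR^2+CR\log m)$ values.

Let $h_m$ be the entropy of $\Sigma_m$ for a fixed trajectory $(Y_j)$. By the subadditive ergodic theorem, $h_m/m$ tends to a constant almost surely and in mean. For each $\eta>0$, the points $Y_1,\dots,Y_m$ stay in the ball of radius $\eta\sqrt m$ with probability bounded below for large $m$. The constant is therefore at most $C\eta^2$, and so it is zero. By stationarity, $\E h_{m+1}-\E h_m$ is the mutual information, given $(Y_j)$, between a new bit $\e_0$ and $\e_0+\Sigma_m$. By Pinsker's inequality it is at least $c\,\E\Delta_m^2$. Hence $\E\Delta_m\to0$.
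\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
By the remark after Lemma \ref{lem:index}, we may pass to $\mu_0$ on a subgroup $G_0$ of finite index. A walk of finite entropy has non-trivial boundary exactly when its entropy grows linearly \cite{KV}. So the first assertion follows from Proposition \ref{prop:entropy}.

For the second, choose $G_0$ triangular or metabelian. It has a finite normal series whose top quotient is abelian, and whose other factors are each embedded in a field by a weight. In the triangular case, use the matrix entries one superdiagonal at a time. In the metabelian case, use a filtration of $M$ with factors $\Z Q/\fp$. Apply Lemma \ref{lem:trivial} to these factors from the bottom up. Every bounded harmonic function then factors through an abelian group, where it is constant by the Choquet--Deny theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meta}]
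Case (1) follows from Proposition \ref{prop:dim1} and Lemma \ref{lem:tails}. In case (2), a weight with $\dim\chi\ge2$ must have characteristic zero, so $G$ has infinite Hirsch length. We apply Propositions \ref{prop:34lower} and \ref{prop:34upper}, Lemma \ref{lem:tails}, and the Paley--Zygmund inequality. The lower bounds in (3) and (4) follow from Proposition \ref{prop:entropy} and Lemma \ref{lem:index}. The upper bound in (3) follows from Theorem \ref{thm:liouville}, since an adapted walk with trivial boundary has zero speed \cite{Va}.
\end{proof}

\section{Summary and examples}\label{sec:summary}

\subsection{Linear groups}

Polycyclic groups are linear over $\Z$, so the following statement contains the polycyclic theorem of \cite{Th}.

\begin{cor}\label{cor:global}
Every adapted walk on an infinite, finitely generated, amenable linear group over a global field has escape exponent $1/2$.
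\end{cor}
\begin{proof}
After a finite extension of the field, the group is virtually triangular. Over a number field it has finite Hirsch length. Over a function field we check (A) and (B) in the proof of Proposition \ref{prop:charp}. Condition (B) holds because the field is finite over $\F_p(z)$. If (A) failed, the conjugates of some $a\in N$ by elements of length at most $R$ would generate a group of order at least $p^{cR^2}$. But the entries of the matrices in this group have poles of order $O(R)$, at a fixed finite set of places. By the Riemann--Roch theorem, the group has order $e^{O(R)}$.
\end{proof}

\emph{Example.} Thick weights do occur. Consider the group generated by the elementary matrices $1+E_{12}$ and $1+E_{23}$ and by $\operatorname{diag}(x,1,y^{-1})$, over $\F_p(x,y)$. Each of its three blocks, in the sense of \cite{EF}, is a lamplighter group over $\Z$. The corner entry, however, ranges over $\F_p[x^{\pm1},y^{\pm1}]$, which spans an infinite-dimensional space over $\F_p(xy)$. So no adapted walk on this group is diffusive. If we set $y=1+x$, every adapted walk becomes diffusive.

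\subsection{Metabelian groups}

Let $M$ and $Q$ be as in Section \ref{sec:meta}, and let $(\chi,\iota)$ be a weight. If $\iota$ vanishes on $U\cap M$, then $\chi$ has finite image. Otherwise, on a subgroup of finite index, $\chi$ comes from a prime in the support of $M$. Neither rank nor dimension increases when a prime is enlarged. So the case of Theorem \ref{thm:meta} can be read from the finitely many minimal primes of the support.

In the table, $G=M\rtimes\Z^k$, and $\Z^k$ acts through multiplication by the listed units. Each estimate holds for every adapted walk. In the last line, $f\in\Z[x,y]$ is any non-zero polynomial that is not a monomial up to sign.

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{llccl}
$M$ & units & $\dim(G)$ & $\de(G)$ & $\E|X_n|$\\ \hline
$\F_p[x^{\pm1},(1+x)^{-1}]$ & $x,\ 1+x$ & $1$ & $1$ & $\simeq n^{1/2}$\\
$\Z[x^{\pm1},y^{\pm1}]/((y-1)^m)$, $m\ge1$ & $x,\ y$ & $2$ & $1$ & $\simeq n^{3/4}$\\
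$\Z[x^{\pm1},(1+x)^{-1}]$ & $x,\ 1+x$ & $2$ & $2$ & $\succeq n/\log n$ and $o(n)$\\
$\Z[x^{\pm1},1/6]$ & $x,\ 2,\ 3$ & $2$ & $2$ & $\succeq n/\log n$ and $o(n)$\\
$\Z[x^{\pm1},y^{\pm1},f^{-1}]$ & $x,\ y,\ f$ & $3$ & $3$ & $\simeq n$
\end{tabular}
\end{center}

\end{document}
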